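\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\operatorname*{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{H}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Weigh}{\mathsf{Weigh}}
\newcommand{\Match}{\mathsf{Match}}
\newcommand{\Draw}{\mathsf{Draw}}
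\DeclarePairedDelimiter{\ket}{\lvert}{\rangle}

\title{Almost-Optimal Quantum Query Algorithms for\\ String Isomorphism under Every Permutation Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{String Isomorphism} problem, a group $G$ of permutations of $N$ positions is fixed, and one asks which elements of $G$ carry one input string to another. Isomorphism of graphs, hypergraphs and Boolean functions are special cases. If one string is known in advance, $O(\sqrt{N\log|G|})$ quantum queries suffice. If both are unknown, the general algorithm of Harrow, Lin and Montanaro (SODA 2017) needs the promise that non-isomorphic inputs are far from isomorphic, and gives no speed-up for the exact problem.

We show that the exact problem with two unknown strings obeys essentially the same bound as with one.
\begin{itemize}
\item For every nontrivial permutation group $G$, the set of all $G$-isomorphisms between two unknown strings can be computed with $\sqrt{N\log|G|}\cdot N^{o(1)}$ quantum queries. As a function of $N$ and $|G|$, this is optimal up to the $N^{o(1)}$ factor, even for deciding isomorphism.
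\item We determine the quantum query complexity of computing the automorphism group of a string, up to $N^{o(1)}$, for each individual group $G$. It is $\sqrt{N\log|G|}\cdot N^{\pm o(1)}$ whenever $G$ is transitive.
\end{itemize}
As a consequence, for every fixed $q\ge2$, isomorphism of $q$-uniform hypergraphs on $n$ vertices has quantum query complexity $n^{(q+1)/2+o(1)}$.

The main tool is a random labeling of the positions that is consistent along the orbits of the unknown automorphism group and separates positions holding different symbols. We construct it by boosting, using shadow tomography to compare the input with a randomly permuted copy of itself.
\end{abstract}

\section{Introduction}

Many isomorphism problems ask whether two tables become equal after their entries are rearranged in some permitted way. The \emph{String Isomorphism} problem is their common generalization. Given a group $G\le S_N$ and strings $x,y\colon[N]\to\Sigma$, the goal is to compute
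\[
\Iso_G(x,y)=\{g\in G: x\circ g=y\},
\]
or just to decide whether this set is empty. The case $x=y$ asks for the automorphism group $\Aut_G(x)=\Iso_G(x,x)$. The graph isomorphism algorithms of Luks \cite{Luk82} and Babai \cite{Bab16} are built around this problem.

We study its quantum query complexity. The group is known, the strings are given by oracles, and computation between queries is free. For every $G$ the decision problem contains unstructured search, by taking $x=0^N$. It therefore needs $\Omega(N)$ classical queries and $\Omega(\sqrt N)$ quantum queries \cite{BBBV97}.

\paragraph*{One unknown string and two}
If $x$ is known, then an isomorphic $y$ belongs to a known list of at most $|G|$ strings. This is an instance of oracle identification \cite{AIK04}. Kothari's algorithm \cite{Kot14}, followed by one Grover search to verify the answer, uses $O(\sqrt{N\log|G|})$ queries.

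Much less was known when both strings are unknown. Nested Grover search decides isomorphism with $\tilde O(\sqrt{N|G|})$ queries, which is useless once $|G|\ge N$.\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $N$.} For cyclic shifts, the pattern matching algorithm of Ramesh and Vinay \cite{RV03} gives $\tilde O(\sqrt N)$. For abelian $G$, the recent state hidden subgroup algorithm of Liu, Carrasco, Eisert and Bellante \cite{LCEB26}, applied to $N^{-1/2}\sum_i\ket{i,x(i)}$, computes $\Aut_G(x)$ with $O(\sqrt N\log|G|)$ queries.

The results for arbitrary groups rely on a promise. Ettinger, H{\o}yer and Knill \cite{EHK04} solve the hidden subgroup problem with $\polylog|G|$ queries, assuming that different cosets receive different symbols. The closest work to ours is by Harrow, Lin and Montanaro \cite{HLM17}. They use $O(\delta^{-1}\log|G|)$ queries to distinguish isomorphic strings from strings that differ in a $\delta$ fraction of the positions under every $g\in G$. The exact problem corresponds to $\delta=1/N$, where this bound is no better than reading the input. We know of no published $o(N)$ bound that covers even all groups of polynomial order.

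This leaves the following question: \emph{is isomorphism of two unknown strings harder, for some groups, than the oracle identification bound suggests?} Our first theorem says that it is not, up to a subpolynomial factor.

\begin{theorem}[String Isomorphism, upper bound]\label{thm:upper}
For every nontrivial $G\le S_N$ and every finite alphabet $\Sigma$, there is a quantum algorithm that, given oracles for $x,y\in\Sigma^N$, outputs $\Iso_G(x,y)$ with high probability using
\[
\sqrt{N\log|G|}\cdot 2^{O(\sqrt{\log N\log\log N})}
\]
queries. The implied constant is absolute.
\end{theorem}

The theorem concerns queries only. Like the algorithms of \cite{EHK04,HLM17}, ours enumerates the group and is not time-efficient. The dependence on $N$ and $|G|$ is almost the best possible.

\begin{theorem}[String Isomorphism, lower bound]\label{thm:lower}
For all integers $2\le d\le N$ there is a group $G\le S_N$ with $|G|\le N^d$ for which deciding isomorphism of binary strings takes $\Omega(\sqrt{Nd})$ quantum queries.
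\end{theorem}

The algorithms of \cite{Kot14,HLM17} work for any \emph{set} of permutations. Theorem~\ref{thm:upper} does not extend that far: for sets of polynomial size the complexity can be almost linear (Observation~\ref{obs:sets}). Any proof must therefore use the group structure.

\paragraph*{A tight bound for each group}
For computing automorphism groups, we get matching bounds group by group. If $S\subseteq[N]$ is $G$-invariant, let $G^S$ be the group of permutations that $G$ induces on $S$. Define
\[
\sigma(G)=\min\sum_{j}\sqrt{|S_j|\log|G^{S_j}|},
\]
where the minimum is over all partitions of $[N]$ into $G$-invariant sets $S_1,S_2,\dots$. For transitive $G$ this equals $\sqrt{N\log|G|}$.

\begin{theorem}[Automorphism groups]\label{thm:every}
For every $G\le S_N$ and every finite alphabet with at least two symbols, the quantum query complexity $Q$ of computing $\Aut_G(x)$ satisfies
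\[
\Omega\bigl(\sigma(G)/\log^2N\bigr)\le Q\le\sigma(G)\cdot2^{O(\sqrt{\log N\log\log N})}.
\]
\end{theorem}

\paragraph*{Hypergraphs and Boolean functions}
A $q$-uniform hypergraph on $n$ vertices is a binary string of length $\binom nq$, acted on by a group of order at most $n!$. A query asks whether a given $q$-set is an edge.

\begin{corollary}\label{cor:hyper}
For every fixed $q\ge2$, deciding whether two unknown $q$-uniform hypergraphs on $n$ vertices are isomorphic has quantum query complexity $n^{(q+1)/2+o(1)}$.
\end{corollary}

The case $q=2$ is graph isomorphism in the adjacency matrix model. For truth tables, exact equivalence costs almost the same as checking equality.

\begin{corollary}\label{cor:boolean}
Deciding whether two unknown functions $\mathbb F_2^n\to\{0,1\}$ are equivalent under a permutation of the variables has quantum query complexity $2^{n/2+o(n)}$. The same holds for linear equivalence and for affine equivalence.
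\end{corollary}

\subsection{Technical Overview}

It is enough to compute $H=\Aut_G(x)$ for a binary string $x$. Our goal is a random labeling $\phi$ of the positions such that any two positions in the same $H$-orbit usually get equal labels, while any two positions with different symbols usually get different labels. A logarithmic number of such labelings determines $H$.

\paragraph*{Approximate symmetries}
Give the positions weights. Shadow tomography \cite{Aar18,COPW26} lets us estimate, for all $g\in G$ simultaneously, the weighted fraction of positions on which $g$ fails to preserve the symbol or the approximate weight. Additive error $N^{-o(1)}$ costs $\sqrt{N\log|G|}\cdot N^{o(1)}$ queries. We obtain an explicit list $C\supseteq H$ of approximate symmetries.

Short random walks along elements of $C$ then give a labeling that nearly determines $x$ and is nearly preserved by every element of $C$. It fails on a small fraction of the weight. As in boosting \cite{FS97}, we would like to increase the weight of the failed positions and repeat.

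\paragraph*{Detecting failures without knowing $H$}
One way for position $i$ to fail is that $\phi(i)\ne\phi(hi)$ for some $h\in H$. We cannot check this directly, since we do not know any nontrivial element of $H$.

Instead, we choose a random $u\in G$, find an approximate isomorphism $g$ between $x$ and $x\circ u$ without looking at $u$, and set $k=gu^{-1}$. The string $x\circ u$ reveals only the coset $Hu$. Hence $k$ and $kh$ have \emph{exactly} the same distribution for every $h\in H$, however inaccurate $g$ may be. This is the hiding argument of the graph non-isomorphism protocol \cite{GMW91}. Now $\phi(ki)$ and $\phi(khi)$ are identically distributed given $\phi$. If they usually equal $\phi(i)$ and $\phi(hi)$ respectively, then $\phi(i)=\phi(hi)$. So it suffices to test the condition $\phi(ki)=\phi(i)$.

\paragraph*{Keeping the weights symmetric}
The new weights must be invariant under $H$, or true automorphisms would be discarded in the next round. We define the weight of a position through its failure \emph{probabilities} in earlier rounds, which become invariant after a random conjugation. Estimating these probabilities takes $\polylog N$ independent reruns of each earlier round, so $L$ rounds cost a factor $(\log N)^{O(L)}$.

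We therefore use only about $\sqrt{\log N/\log\log N}$ rounds. The same balance between recursion depth and logarithmic overhead appears in quantum algorithms for minimal string rotation \cite{AJ22} and string synchronizing sets \cite{JN23}. With so few rounds, each round must do well on all but an $\exp(-\sqrt{\ln N\ln\ln N})$ fraction of the weight. At the same time the walks must stay short, because the weights may drift slightly at every step. We meet both requirements by repeatedly reweighting the edges of the walk.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation and states the known results that we use. Section~\ref{sec:label} constructs the labeling. Section~\ref{sec:iso} derives the upper bound and proves the lower bounds. Section~\ref{sec:apps} treats hypergraphs and Boolean functions, and Section~\ref{sec:open} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

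\subsection{Notation}
We write $[N]=\{1,\dots,N\}$, and $\log$ has base $2$. Permutations act on the left, so $(gh)i=g(hi)$ and $(x\circ g)(i)=x(gi)$. For $w\colon[N]\to\mathbb R_{>0}$, put $\|w\|=\sum_iw(i)$. For nonempty $U\subseteq[N]$, put $\ket U=|U|^{-1/2}\sum_{i\in U}\ket i$.

A stochastic matrix $P$ is a nonnegative $N\times N$ matrix whose rows $P_i$ are probability distributions. We use $\TV$ for total variation distance, and $\Ent$ and $\KL$ for entropy and relative entropy in nats. Pinsker's inequality states that $\TV(\mu,\nu)\le\sqrt{\KL(\mu\|\nu)/2}$.

\subsection{Computational Model}
Symbols are encoded as bit strings, and a query to $x$ applies $\ket{i,z}\mapsto\ket{i,z\oplus x(i)}$. Operations that do not depend on the input are free. The quantum query complexity of a function is the least worst-case number of queries needed to compute it with probability at least $2/3$. One query to $x$ simulates a query to $x\circ u$ exactly, for any known $u$.

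\emph{With high probability} (w.h.p.) means with probability at least $1-N^{-c}$, for a constant $c$ of our choice. Every subroutine is stopped at its stated query bound, and returns an arbitrary answer of the right type if it has not finished.

\subsection{Basic Quantum Primitives}

\begin{lemma}[Counting and state preparation \cite{Gro96,BHMT02}]\label{lem:prep}
Given a membership oracle for $U\subseteq[N]$, each of the following can be done w.h.p.
\begin{enumerate}
\item[(a)] Estimate $|U|$ within a factor $1\pm\delta$, for $0<\delta<1$, using $\tilde O(\sqrt N/\delta)$ queries.
\item[(b)] If $U\ne\emptyset$, prepare the state $\ket U^{\otimes m}$ using $\tilde O(\sqrt{Nm})$ queries.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is quantum approximate counting. For (b), first use (a) to certify either $|U|\le4m$ or $|U|\ge m$. In the first case, list $U$ by repeated Grover search. In the second case, prepare each copy by amplitude amplification with $\tilde O(\sqrt{N/m})$ queries. After a successful measurement of the membership bit, the state is exactly $\ket U$. (See \cite{Ham22} for a weighted version.)
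\end{proof}

We need a shadow tomography bound that is linear in the logarithm of the number of observables. It is due to Chen, O'Donnell, Pelecanos and Wright.

\begin{theorem}[Shadow tomography \cite{COPW26}]\label{thm:shadow}
Let $E_1,\dots,E_M$ be known operators on $\mathbb C^d$ with $0\preceq E_a\preceq I$. From
\[
O\bigl(\delta^{-3}\sqrt{\log d}\cdot\log(M+\delta^{-2}\log d)\bigr)
\]
copies of an unknown state $\rho$, one can compute estimates that, with probability at least $9/10$, are all within $\delta$ of the respective values $\operatorname{tr}(E_a\rho)$.
\end{theorem}

Coordinatewise medians of $O(\log N)$ repetitions make all the estimates correct w.h.p.

\subsection{Correlated Sampling and the Adversary Bound}

\begin{lemma}[Correlated sampling \cite{KT02,Hol09}]\label{lem:corr}
For every stochastic matrix $P$ there is a random map $\phi\colon[N]\to[N]$ such that, for all $i$ and $j$, the value $\phi(i)$ has distribution $P_i$ and $\Pr[\phi(i)\ne\phi(j)]\le2\TV(P_i,P_j)$.
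\end{lemma}

\begin{lemma}[Adversary bound \cite{Amb02,BSS03}]\label{lem:adv}
Let $f$ be a function on $\{0,1\}^N$, and let $\mathcal U,\mathcal V$ be disjoint nonempty sets of inputs. Suppose every pair in $E\subseteq\mathcal U\times\mathcal V$ has Hamming distance one and different values of $f$. Then computing $f$ takes $\Omega(|E|/\sqrt{|\mathcal U||\mathcal V|})$ quantum queries. In particular, if $E$ is biregular with degrees $a$ and $b$, the bound is $\Omega(\sqrt{ab})$.
\end{lemma}

This is the spectral adversary bound for the adjacency matrix of $E$. That matrix has norm at least $|E|/\sqrt{|\mathcal U||\mathcal V|}$, and the pairs that differ in a given coordinate form a matching.

\section{Consistent Labelings for Permutation Groups}\label{sec:label}

Fix a nontrivial group $G\le S_N$, and put $\lambda=\sqrt{\ln N\ln\ln N}$. This section proves the following theorem.

\begin{theorem}[Consistent labeling]\label{thm:label}
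There is a quantum algorithm that makes $\sqrt{N\log|G|}\cdot e^{O(\lambda)}$ queries to $x\in\{0,1\}^N$ and outputs the table of a random map $\phi\colon[N]\to[N]$ such that, for all $i,j\in[N]$:
\begin{itemize}
\item \textbf{Consistency:} if $j=hi$ for some $h\in\Aut_G(x)$, then $\Pr[\phi(i)=\phi(j)]\ge0.9$.
\item \textbf{Separation:} if $x(i)\ne x(j)$, then $\Pr[\phi(i)=\phi(j)]\le0.1$.
\end{itemize}
\end{theorem}

We assume that $N$ exceeds a large absolute constant. Otherwise we read $x$ and let $\phi(i)$ be the first position holding the symbol $x(i)$. We use the parameters
\[
\theta=\tfrac1{200},\qquad \ell=\lceil6\theta^{-2}\ln N\rceil,\qquad \eta=1/\ell,\qquad A=\lceil2\lambda/\theta\rceil,\qquad \eps=\eta e^{-2A},\qquad \beta=e^{-2\lambda}.
\]
Here $\ell$ is the length of our random walks, $\eta$ is the permitted change of log-weight in one step, and $A$ is the number of times the edges are reweighted. We have $1/\eps=e^{O(\lambda)}$ and
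\begin{equation}\label{eq:params}
e^{-\theta A}\le\beta,\qquad e^A\eps\le\eta,\qquad e\ell e^A\eps\le\beta.
\end{equation}

\subsection{Comparing Weighted Strings}

\begin{definition}[Weighted strings]
A \emph{weighted string} is a pair $X=(x,v)$ with $x\in\{0,1\}^N$ and $v\colon[N]\to\mathbb R_{>0}$. Let $Y=(y,v')$ be another one. A pair $(i,j)$ is a \emph{$\tau$-mismatch} of $(Y,X)$ if $y(i)\ne x(j)$ or $|\ln v'(i)-\ln v(j)|>\tau$. For $g\in G$, define
\[
\Delta_\tau(g;Y,X)=\frac1{\|v'\|+\|v\|}\sum_{i:\ (i,gi)\text{ is a $\tau$-mismatch}}\bigl(v'(i)+v(gi)\bigr)\in[0,1].
\]
We write $X\circ u=(x\circ u,v\circ u)$. Two weighted strings are \emph{$\gamma$-close} if their symbols agree and their log-weights differ by at most $\gamma$ at every position.
\end{definition}

\begin{observation}\label{obs:delta}
\leavevmode
\begin{enumerate}
\item[(a)] $\Delta_\tau(g;Y\circ u,X)=\Delta_\tau(gu^{-1};Y,X)$ for all $g,u\in G$.
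\item[(b)] If $X'$ and $Y'$ are $\gamma$-close to $X$ and $Y$ respectively, and $\gamma\le1/4$, then
$\Delta_{\tau+2\gamma}(g;Y',X')\le2\Delta_\tau(g;Y,X)$.
\end{enumerate}
\end{observation}
\begin{proof}
For (a), change the summation variable from $i$ to $ui$. For (b), every $(\tau+2\gamma)$-mismatch of $(Y',X')$ is a $\tau$-mismatch of $(Y,X)$, and each normalized weight changes by a factor of at most $e^{2\gamma}\le2$.
\end{proof}

The \emph{type} of position $i$ in $(x,v)$ is the pair $(x(i),v(i))$. A query to a weighted string returns a type. The next lemma contains all the quantum computation in our algorithm.

\begin{lemma}[Estimating all mismatch weights]\label{lem:estimate}
Suppose the types in $X=(x,v)$ and $Y=(y,v')$ come from a known list of size $J\le N$. Each of the following can be done w.h.p.
\begin{enumerate}
\item[(a)] For $0\le\tau\le\ln2$ and $0<\zeta<1$, estimate $\Delta_\tau(g;Y,X)$ within $\pm\zeta$ for all $g\in G$, using $\sqrt{N\log|G|}\cdot\poly(J,1/\zeta,\log N)$ queries.
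\item[(b)] Fix a distribution $p$ with $\frac23\le p(i)\|v\|/v(i)\le\frac32$ for all $i$, and draw $m$ independent samples from it, using $\tilde O(J\sqrt{Nm})$ queries.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_a$ and $V_a$ be the sets of positions of type $a$ in $Y$ and in $X$, and let $\omega_a$ be the weight of type $a$.

(a) Put $\delta=\zeta/(8J)$. Estimate all sizes $|U_a|$ and $|V_b|$ within a factor $1\pm\delta$. This also identifies the empty sets. Fix nonempty $U=U_a$ and $V=V_b$. Consider the test that applies $\ket i\mapsto\ket{gi}$ to the first register of $\ket U\ket V$ and then performs a swap test \cite{BCWW01}. It accepts with probability $(1+\alpha_g^2)/2$, where
\[
\alpha_g=\frac{|gU\cap V|}{\sqrt{|U||V|}}.
\]
Apply Theorem~\ref{thm:shadow} to these $|G|$ tests, in dimension $N^2$ and with accuracy $\delta^2/2$. It needs $\log|G|\cdot\poly(1/\delta,\log N)$ copies of $\ket U\ket V$. By Lemma~\ref{lem:prep}, these cost $\sqrt{N\log|G|}\cdot\poly(1/\delta,\log N)$ queries. We obtain estimates in $[0,1]$ of all $\alpha_g$, each within $\pm\delta$. Multiplying by our estimate of $\sqrt{|U||V|}$ gives $|gU\cap V|$ with error at most $2\delta\sqrt{|U||V|}\le\delta(|U|+|V|)$.

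Call types $a,b$ compatible if they have the same symbol and $|\ln\omega_a-\ln\omega_b|\le\tau$. With $W=\|v'\|+\|v\|$, we have
\[
\bigl(1-\Delta_\tau(g;Y,X)\bigr)W=\sum_{a,b\text{ compatible}}(\omega_a+\omega_b)\,|gU_a\cap V_b|.
\]
Compatible types satisfy $\omega_a+\omega_b\le3\min\{\omega_a,\omega_b\}$. So our estimate of the right side has error at most
\[
3\delta\sum_{a,b}\bigl(\omega_a|U_a|+\omega_b|V_b|\bigr)=3\delta JW.
\]
We also know $W$ within a factor $1\pm\delta$. The quotient has error at most $(3J+1)\delta/(1-\delta)\le\zeta$.

(b) Estimate each $|V_b|$ within a factor $1\pm1/5$. For each nonempty $V_b$, measure $m$ copies of $\ket{V_b}$. To produce a sample, choose $b$ with probability proportional to $\omega_b$ times the estimate of $|V_b|$, and return the next unused outcome for $V_b$.
\end{proof}

\subsection{Smoothing along Approximate Symmetries}

This subsection is classical. Given a weighted string $X=(x,w)$, call $(i,j)$ \emph{faulty} if it is an $\eta$-mismatch of $(X,X)$. This relation is symmetric. For a stochastic matrix $P$, put
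\[
\miss_P(i)=\sum_{j:\ x(j)\ne x(i)}P_{ij},
\]
and call $(i,j)$ \emph{$P$-long} if $\TV(P_i,P_j)>3\theta$.

We want a matrix with few misses and few long pairs. It is important that the matrix in the next lemma does not depend on $x$ or $w$, which we cannot afford to read. The proof combines multiplicative weights \cite{AHK12} with the entropy method for random walks \cite{KV83,BDKY15}. The statement is related in spirit to hop-constrained expander decompositions \cite{HRG22}.

\begin{lemma}[Smoothing]\label{lem:smooth}
For every symmetric stochastic matrix $M$ there is a stochastic matrix $P=P(M)$ with the following property. If a weighted string $(x,w)$ satisfies
\begin{equation}\label{eq:fewfaulty}
\sum_{(i,j)\text{ faulty}}w(i)M_{ij}\le\eps\|w\|,
\end{equation}
then
\[
\textup{(a)}\quad\sum_iw(i)\miss_P(i)\le\beta\|w\|,
\qquad\qquad
\textup{(b)}\quad\sum_{(i,j)\ P\text{-long}}w(i)M_{ij}\le\beta\|w\|.
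\]
\end{lemma}
\begin{proof}
Start with $F^{(1)}=M$. For $a=1,\dots,A$, define
\[
d^{(a)}_i=\sum_jF^{(a)}_{ij},\qquad
K^{(a)}_{ij}=\frac{F^{(a)}_{ij}}{d_i^{(a)}},\qquad
P^{(a)}=\frac1\ell\sum_{t=0}^{\ell-1}\bigl(K^{(a)}\bigr)^t,\qquad
F^{(a+1)}_{ij}=F^{(a)}_{ij}\,e^{\TV(P^{(a)}_i,P^{(a)}_j)}.
\]
Set $P=\frac1A\sum_{a=1}^AP^{(a)}$. Every $F^{(a)}$ is symmetric and satisfies $M\le F^{(a)}\le e^AM$ entrywise. In particular $d_i^{(a)}\ge1$. When $a$ is fixed, we drop it from $F$, $d$ and $K$, and write $K^t_i$ for row $i$ of the $t$-th power of $K$.

\emph{Proof of (a).} It suffices to prove the bound for each $P^{(a)}$. Run the walk $K$ from a position $i_0$. Its symbol can change only on a faulty step. If the first faulty step goes from $i$ to $j$ after $t<\ell$ earlier steps, then $w(i_0)\le e^{\eta t}w(i)\le e\,w(i)$. Therefore
\[
\sum_{i_0}w(i_0)\miss_{P^{(a)}}(i_0)\le e\sum_{t=0}^{\ell-1}\ \sum_{(i,j)\text{ faulty}}w(i)K_{ij}\sum_{i_0}(K^t)_{i_0i}.
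\]
Since $F$ is symmetric, $d$ is stationary for $K$. Hence $\sum_{i_0}(K^t)_{i_0i}\le\sum_{i_0}d_{i_0}(K^t)_{i_0i}=d_i$. By \eqref{eq:fewfaulty} and \eqref{eq:params}, the right side is at most
\[
e\ell\sum_{(i,j)\text{ faulty}}w(i)F_{ij}\le e\ell e^A\eps\|w\|\le\beta\|w\|.
\]

\emph{Proof of (b).} Let $Z_a=\sum_{i,j}w(i)F^{(a)}_{ij}$, so $Z_a\ge Z_1=\|w\|$. Fix $a\le A$ and define the distribution $\pi_i=w(i)d_i/Z_a$. It is almost stationary. Indeed, symmetry of $F$ gives $(\pi K)_j-\pi_j=Z_a^{-1}\sum_iF_{ij}(w(i)-w(j))$. The difference $w(i)-w(j)$ is at most $\eta w(i)$ on non-faulty pairs and at most $w(i)$ on faulty pairs. Thus
\begin{equation}\label{eq:stationary}
\TV(\pi K,\pi)\le\frac1{Z_a}\sum_{i,j}F_{ij}\max\{w(i)-w(j),0\}\le\eta+e^A\eps\le2\eta.
\end{equation}

Choose $i\sim\pi$ and $j\sim K_i$, and put $h_t=\Ex\Ent(K_i^t)\in[0,\ln N]$. The row $K_i^{t+1}$ is the average of $K_j^t$ over $j\sim K_i$. Therefore
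\[
\Ex\KL(K_j^t\,\|\,K_i^{t+1})=h_{t+1}-\Ex\Ent(K_j^t)\le h_{t+1}-h_t+2\eta\ln N,
\]
where the inequality follows from \eqref{eq:stationary}. Averaged over $0\le t<\ell$, the right side is at most $3\ln N/\ell$.

The distributions $P_i^{(a)}$ and $\frac1\ell\sum_{t=0}^{\ell-1}K_i^{t+1}$ are within total variation distance $1/\ell$. By convexity of $\TV$, Pinsker's inequality and Jensen's inequality,
\[
\Ex\TV(P_i^{(a)},P_j^{(a)})\le\frac1\ell+\frac1\ell\sum_{t=0}^{\ell-1}\Ex\TV(K_i^{t+1},K_j^t)\le\frac1\ell+\sqrt{\frac{3\ln N}{2\ell}}\le\theta.
\]
The pair $(i,j)$ has probability $w(i)F_{ij}/Z_a$, and $e^z\le1+2z$ for $z\in[0,1]$. It follows that $Z_{a+1}\le(1+2\theta)Z_a$, and so $Z_{A+1}\le e^{2\theta A}\|w\|$.

If $(i,j)$ is $P$-long, convexity gives $\sum_a\TV(P_i^{(a)},P_j^{(a)})>3\theta A$, so $F^{(A+1)}_{ij}\ge e^{3\theta A}M_{ij}$. The sum in (b) is therefore at most $e^{-3\theta A}Z_{A+1}\le e^{-\theta A}\|w\|\le\beta\|w\|$.
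\end{proof}

Lemma~\ref{lem:smooth} handles an average over approximate symmetries. With a few samples from the weights, we can handle each approximate symmetry separately.

\begin{lemma}[Smoothing for every candidate]\label{lem:all}
There is a randomized procedure that takes a nonempty set $C\subseteq G$ and $m=\lceil\beta^{-1}\log|G|\rceil$ independent samples from a distribution $p$, and outputs a stochastic matrix $P$, with the following guarantee. Suppose $X=(x,w)$ satisfies $\frac12\le p(i)\|w\|/w(i)\le2$ for all $i$, and $\Delta_\eta(g;X,X)\le\eps$ for all $g\in C$. Then:
\begin{enumerate}
\item[(a)] The output always satisfies $\sum_iw(i)\miss_P(i)\le\beta\|w\|$.
\item[(b)] For each fixed $g\in C$, we have $\Ex\sum_iw(i)\one[(i,gi)\text{ is $P$-long}]\le14\beta\|w\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i_1,\dots,i_m$ be the samples. Keep a score $s(g)$ for each $g\in C$, initially zero. In round $t=1,\dots,m$, let $\nu_t$ be the distribution on $C$ proportional to $2^{s(g)}$, and set
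\[
M^{[t]}_{ij}=\tfrac12\Pr_{g\sim\nu_t}[gi=j]+\tfrac12\Pr_{g\sim\nu_t}[gj=i],\qquad P^{[t]}=P(M^{[t]}).
\]
Then add one to $s(g)$ for every $g$ such that $(i_t,gi_t)$ is $P^{[t]}$-long. At the end, output $P^{[t]}$ for a uniformly random $t\in[m]$.

Each $M^{[t]}$ is symmetric and stochastic, and
\[
\sum_{(i,j)\text{ faulty}}w(i)M^{[t]}_{ij}=\|w\|\Ex_{g\sim\nu_t}\Delta_\eta(g;X,X)\le\eps\|w\|.
\]
So Lemma~\ref{lem:smooth} applies in every round, which proves (a).

For (b), put $f_t(g)=\sum_ip(i)\one[(i,gi)\text{ is $P^{[t]}$-long}]$. Given the earlier samples, this is the probability that $s(g)$ increases in round $t$. By Lemma~\ref{lem:smooth}(b),
\[
\Ex_{g\sim\nu_t}f_t(g)\le2\sum_{(i,j)\ P^{[t]}\text{-long}}p(i)M^{[t]}_{ij}\le4\beta.
\]
Hence the final scores satisfy $\Ex\sum_{g\in C}2^{s(g)}\le|G|(1+4\beta)^m$. For each fixed $g\in C$, Jensen's inequality gives
\[
\sum_{t=1}^m\Ex f_t(g)=\Ex s(g)\le\log|G|+m\log(1+4\beta)\le7\beta m.
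\]
Divide by $m$ and use $w(i)\le2p(i)\|w\|$.
\end{proof}

\subsection{Construction of the Labeling}

Our procedures output a labeling together with a group element that is used to test it.

\begin{definition}[Bad positions]
Let $\phi\colon[N]\to[N]$ and $k\in G$. Position $i$ is \emph{bad} for $(x;\phi,k)$ if
\[
x(\phi(i))\ne x(i)\qquad\text{or}\qquad\phi(ki)\ne\phi(i).
\]
\end{definition}

Given $\phi$ and $k$, badness can be evaluated exactly, in superposition, with $O(1)$ queries to $x$. Set
\[
\gamma=\eta/8,\qquad\zeta=\eps/20,\qquad L=\lceil100\lambda^{-1}\ln N\rceil,\qquad R=\lceil2\gamma^{-2}\lambda^2L\ln N\rceil.
\]
Note that $L$ and $R$ are at most $\polylog N$. For $r=1,\dots,L$ we define three procedures, each taking an oracle for an arbitrary binary string. All calls use fresh workspace and fresh randomness.

\paragraph*{Procedure $\Weigh_r(x)$.}
For each $r'<r$, call $\Draw_{r'}(x)$ independently $R$ times and store the resulting pairs $(\phi,k)$. Let $c(i)$ be the number of stored pairs such that $i$ is bad for $(x;\phi,k)$. Return an oracle for the weighted string $(x,v)$ with $v(i)=e^{\lambda c(i)/R}$.

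\medskip\noindent
The types of this weighted string come from a known list of size at most $2(LR+1)$. One query to it costs $O(LR)$ queries to $x$.

\paragraph*{Procedure $\Match_r(x)$.}
\begin{enumerate}
\item Let $X=\Weigh_r(x)$.
\item Choose $u\in G$ uniformly at random, and let $Y=\Weigh_r(x\circ u)$.
\item Estimate $\Delta_{2\gamma}(\,\cdot\,;Y,X)$ within $\pm\zeta$ on all of $G$, by Lemma~\ref{lem:estimate}(a). Let $g$ minimize the estimate, with ties broken by a fixed order on $G$. Put $k=gu^{-1}$.
\item Estimate $\Delta_{6\gamma}(\,\cdot\,;X,X)$ within $\pm\zeta$ on all of $G$. Let $C$ consist of the identity and all elements whose estimate is at most $9\zeta$.
\item Draw $m=\lceil\beta^{-1}\log|G|\rceil$ samples from $X$ by Lemma~\ref{lem:estimate}(b). Apply Lemma~\ref{lem:all} to $C$ and these samples, obtaining $P$.
\item Sample $\phi$ from $P$ by Lemma~\ref{lem:corr}. Return $(\phi,k)$.
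\end{enumerate}

\paragraph*{Procedure $\Draw_r(x)$.}
Choose $s\in G$ uniformly at random, let $(\phi,k)=\Match_r(x\circ s)$, and return $(s\phi s^{-1},\,sks^{-1})$.

\medskip
Let $a_r^x(i)$ and $b_r^x(i)$ be the probabilities that $i$ is bad for $x$ and the output of $\Match_r(x)$ and of $\Draw_r(x)$, respectively. These are the exact probabilities, including all executions in which some subroutine fails. For $1\le r\le L+1$, define the \emph{ideal weights}
\begin{equation}\label{eq:ideal}
w_r^x(i)=\exp\Bigl(\lambda\sum_{r'<r}b_{r'}^x(i)\Bigr).
\end{equation}
The procedure $\Weigh_r$ estimates these weights. Failures at lower levels are already part of the quantities being estimated, so the analysis needs no union bound over the recursion tree.

\subsection{Analysis of Symmetry}

The two lemmas in this subsection are exact identities. They hold whether or not the estimates in the procedures are accurate.

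\begin{lemma}[Equivariance of the weights]\label{lem:equiv}
For all $x$, $r$ and $j$,
\begin{equation}\label{eq:twirl}
b_r^x(j)=\Ex_{s\in G}a_r^{x\circ s}(s^{-1}j).
\end{equation}
Moreover, $b_r^{x\circ u}=b_r^x\circ u$ and $w_r^{x\circ u}=w_r^x\circ u$ for every $u\in G$.
\end{lemma}
\begin{proof}
By the definition of badness, $si$ is bad for $(x;s\phi s^{-1},sks^{-1})$ if and only if $i$ is bad for $(x\circ s;\phi,k)$. This gives \eqref{eq:twirl}. Substituting $s'=us$, we get
\[
b_r^{x\circ u}(i)=\Ex_sa_r^{x\circ(us)}(s^{-1}i)=\Ex_{s'}a_r^{x\circ s'}(s'^{-1}ui)=b_r^x(ui).
\]
The claim about the weights follows from \eqref{eq:ideal}.
\end{proof}

\begin{lemma}[Invariance of the test element]\label{lem:hide}
Let $h\in\Aut_G(x)$ and $(\phi,k)=\Draw_r(x)$. Then $(\phi,kh)$ has the same distribution as $(\phi,k)$.
\end{lemma}
\begin{proof}
We first prove this for $\Match_r(x)$. Apart from forming the product $k=gu^{-1}$, that procedure uses $u$ only to simulate the oracle for $x\circ u$. So the conditional distribution of $(\phi,g)$ given $u$ depends only on the string $x\circ u$. Since $x\circ(h^{-1}u)=x\circ u$ and $u$ is uniform, the triples $(\phi,g,u)$ and $(\phi,g,h^{-1}u)$ have the same distribution. Hence so do $(\phi,gu^{-1})$ and $(\phi,gu^{-1}h)$.

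For $\Draw_r(x)$, condition on $s$ and apply this to $s^{-1}hs\in\Aut_G(x\circ s)$. Replacing $k$ by $ks^{-1}hs$ replaces $sks^{-1}$ by $sks^{-1}h$.
\end{proof}

\subsection{Analysis of Bad Positions}

The next lemma is the guarantee for one round of boosting.

\begin{lemma}[Growth of the total weight]\label{lem:growth}
For all $x$ and all $r\in[L]$, we have $\|w_{r+1}^x\|\le2e^{6\theta\lambda}\|w_r^x\|$.
\end{lemma}
\begin{proof}
Write $w=w_r^x$ and $X^*=(x,w)$. We first show that, for every $x$,
\begin{equation}\label{eq:match}
\sum_iw_r^x(i)\,e^{\lambda a_r^x(i)}\le2e^{6\theta\lambda}\|w_r^x\|.
\end{equation}
Consider one call of $\Match_r(x)$. Replace the three uses of Lemma~\ref{lem:estimate} in Steps 3--5 by ideal versions that never fail. This changes the probability of any event by at most $N^{-2}$. The recursive calls in Steps 1 and 2 are left unchanged.

\emph{The weights are accurate.} In $\Weigh_r(x)$, the count $c(i)$ is a sum of at most $LR$ independent indicators, and $\lambda\Ex[c(i)]/R=\ln w(i)$. Hoeffding's inequality gives
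\[
\Pr\bigl[|\lambda c(i)/R-\ln w(i)|>\gamma\bigr]\le2\exp\Bigl(-\frac{2\gamma^2R}{\lambda^2L}\Bigr)\le2N^{-4}.
\]
The same bound holds for $x\circ u$, whose ideal weights are $w\circ u$ by Lemma~\ref{lem:equiv}. Let $\mathcal E$ be the event that $X$ is $\gamma$-close to $X^*$ and $Y$ is $\gamma$-close to $X^*\circ u$. Then $\Pr[\mathcal E]\ge1-N^{-2}$.

\emph{The test element is a candidate.} Assume $\mathcal E$. We apply Observation~\ref{obs:delta} repeatedly. Since $\Delta_0(u;X^*\circ u,X^*)=0$, we have $\Delta_{2\gamma}(u;Y,X)=0$. The minimizer in Step 3 therefore satisfies $\Delta_{2\gamma}(g;Y,X)\le2\zeta$. It follows that
\[
\Delta_{4\gamma}(k;X^*,X^*)=\Delta_{4\gamma}(g;X^*\circ u,X^*)\le4\zeta,
\qquad\text{and hence}\qquad
\Delta_{6\gamma}(k;X,X)\le8\zeta.
\]
Thus $k\in C$. Moreover, every $g'\in C$ has $\Delta_{6\gamma}(g';X,X)\le10\zeta$, so
\[
\Delta_\eta(g';X^*,X^*)=\Delta_{8\gamma}(g';X^*,X^*)\le20\zeta=\eps.
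\]
Finally, the distribution $p$ in Step 5 is pointwise within a factor $\frac32e^{2\gamma}\le2$ of $w/\|w\|$. So $X^*$, $C$ and $p$ satisfy the hypotheses of Lemma~\ref{lem:all}.

\emph{Few positions are often bad.} Condition on an outcome of Steps 1--4 in $\mathcal E$, and on $p$. Then $k$ is a fixed element of $C$, while the samples in Step 5 are fresh. Lemma~\ref{lem:all} gives $\sum_iw(i)\xi_0(i)\le15\beta\|w\|$, where
\[
\xi_0(i)=\Ex\Bigl[\one_{\mathcal E}\cdot\bigl(\miss_P(i)+\one[(i,ki)\text{ is $P$-long}]\bigr)\Bigr].
\]
Given $P$ and $k$, Lemma~\ref{lem:corr} shows that $x(\phi(i))\ne x(i)$ with probability $\miss_P(i)$. It also shows that $\phi(ki)\ne\phi(i)$ with probability at most $6\theta$, unless $(i,ki)$ is $P$-long. Returning to the real procedure, we obtain
\[
a_r^x(i)\le6\theta+\xi(i),\qquad\text{where }\ \xi(i)=\min\{1,\ \xi_0(i)+2N^{-2}\}.
\]
For large $N$ we have $\sum_iw(i)\xi(i)\le(15\beta+2N^{-2})\|w\|\le e^{-\lambda}\|w\|$. Convexity gives $e^{\lambda z}\le1+e^\lambda z$ for $z\in[0,1]$. Therefore
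\[
\sum_iw(i)e^{\lambda a_r^x(i)}\le e^{6\theta\lambda}\sum_iw(i)\bigl(1+e^\lambda\xi(i)\bigr)\le2e^{6\theta\lambda}\|w\|,
\]
which is \eqref{eq:match}.

To pass from $\Match_r$ to $\Draw_r$, use \eqref{eq:twirl}, Jensen's inequality and $w_r^x(si)=w_r^{x\circ s}(i)$:
\[
\|w_{r+1}^x\|=\sum_jw_r^x(j)e^{\lambda b_r^x(j)}\le\Ex_{s\in G}\sum_iw_r^{x\circ s}(i)\,e^{\lambda a_r^{x\circ s}(i)}\le2e^{6\theta\lambda}\|w_r^x\|.
\]
The last step applies \eqref{eq:match} to $x\circ s$ and uses $\|w_r^{x\circ s}\|=\|w_r^x\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
Choose $r\in[L]$ uniformly at random, let $(\phi,k)=\Draw_r(x)$, and output $\phi$.

Since $\|w_1^x\|=N$, Lemma~\ref{lem:growth} gives $w_{L+1}^x(i)\le N(2e^{6\theta\lambda})^L$ for every $i$. Taking logarithms in \eqref{eq:ideal}, we get, for every $i$ and for large $N$,
\begin{equation}\label{eq:rarelybad}
\Pr[i\text{ is bad}]=\frac1L\sum_{r=1}^Lb_r^x(i)\le\frac{\ln N}{\lambda L}+\frac{\ln2}\lambda+6\theta\le0.05.
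\end{equation}

\emph{Separation.} If $x(i)\ne x(j)$ and $\phi(i)=\phi(j)$, then the symbol at this common position differs from $x(i)$ or from $x(j)$. So one of $i,j$ is bad. By \eqref{eq:rarelybad}, this has probability at most $0.1$.

\emph{Consistency.} Let $j=hi$ with $h\in\Aut_G(x)$. By Lemma~\ref{lem:hide}, the labels $\phi(ki)$ and $\phi(kj)$ have the same conditional distribution given $\phi$. If $\phi(i)\ne\phi(j)$, it follows that
\[
\Pr[\phi(ki)=\phi(i)\mid\phi]+\Pr[\phi(kj)=\phi(j)\mid\phi]\le1,
\]
and so $\Pr[i\text{ is bad}\mid\phi]+\Pr[j\text{ is bad}\mid\phi]\ge1$. Taking expectations and using \eqref{eq:rarelybad} gives $\Pr[\phi(i)\ne\phi(j)]\le0.1$.

\emph{Query complexity.} The number of types is $\polylog N$, and both $1/\zeta$ and $1/\beta$ are $e^{O(\lambda)}$. By Lemma~\ref{lem:estimate}, Steps 3--6 of $\Match_r$ make at most $\mathcal T=\sqrt{N\log|G|}\cdot e^{O(\lambda)}$ queries. The cost $\mathcal T_r$ of $\Draw_r$ thus satisfies
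\[
\mathcal T_r\le\mathcal T+2R\sum_{r'<r}\mathcal T_{r'}.
\]
By induction, $\mathcal T_r\le(2R+1)^{r-1}\mathcal T$. Finally, $L\ln(2R+1)=O(\lambda^{-1}\ln N\ln\ln N)=O(\lambda)$.
\end{proof}

\section{String Isomorphism and Automorphism Groups}\label{sec:iso}

\subsection{The Upper Bound}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
First let $x$ be binary. Draw $O(\log N)$ independent labelings by Theorem~\ref{thm:label}, and write $i\approx j$ if a majority of them give $i$ and $j$ the same label. By Hoeffding's inequality and a union bound over the $N^2$ pairs, both of the following hold w.h.p.: positions in the same orbit of $\Aut_G(x)$ satisfy $i\approx j$, and $i\approx j$ implies $x(i)=x(j)$. In that case
\[
\Aut_G(x)=\{g\in G: i\approx gi\text{ for all }i\in[N]\},
\]
and the right side is computed without further queries.

For a general alphabet, choose $O(\log N)$ independent uniformly random functions $f\colon\Sigma\to\{0,1\}$. With high probability, any two distinct symbols occurring in $x$ are separated by one of them. Then $\Aut_G(x)=\bigcap_f\Aut_G(f\circ x)$. A query to $f\circ x$ costs two queries to $x$.

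For two strings, let $G'=G\wr S_2$ act on $[N]\times\{1,2\}$, and define $z(i,1)=y(i)$ and $z(i,2)=x(i)$. An element $g\in G$ lies in $\Iso_G(x,y)$ exactly when the permutation
\[
(i,1)\mapsto(gi,2),\qquad(j,2)\mapsto(g^{-1}j,1)
\]
lies in $\Aut_{G'}(z)$. Since $G'$ has degree $2N$ and order $2|G|^2$, the claimed bound follows.
\end{proof}

\subsection{Matching Lower Bounds}

From now on we identify a subset of $[N]$ with its indicator string.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $d$ disjoint blocks of $B=\lfloor N/d\rfloor$ positions. Let $G=\mathbb Z_B\wr S_d$ rotate each block, permute the blocks, and fix the remaining positions. Then $|G|=B^dd!\le N^d$.

Put $t=\lfloor d/2\rfloor$. Let $\mathcal U$ and $\mathcal V$ consist of the sets of sizes $t$ and $t+1$, respectively, with at most one point in each block and none outside the blocks. A fixed $x\in\mathcal U$ is isomorphic to every member of $\mathcal U$ and to no member of $\mathcal V$. The inclusion relation is biregular with degrees $(d-t)B\ge N/4$ and $t+1\ge d/2$. Apply Lemma~\ref{lem:adv}.
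\end{proof}

For an arbitrary group we use random bases, a standard way to bound the order of a permutation group (see \cite{Bab81}).

\begin{lemma}\label{lem:peel}
Let $Q$ be the quantum query complexity of computing $\Aut_G(x)$ for binary $x$. Every nonempty $G$-invariant set $S$ has a $G$-invariant subset $S'$ with $|S'|\ge|S|/2$ and
\[
\sqrt{|S'|\log|G^{S'}|}=O(Q\log N).
\]
\end{lemma}
\begin{proof}
For $T\subseteq[N]$, let $G_{(T)}$ be its pointwise stabilizer, and let $\cl(T)\supseteq T$ be the set of points fixed by every element of $G_{(T)}$. Put $n=|S|$. For $0\le t\le n$, define
\[
S_t=\Bigl\{i\in S:\ \Pr_T[i\notin\cl(T)]\le\tfrac12\Bigr\},
\]
where $T$ is a uniformly random $t$-subset of $S$. Since $\cl(gT)=g\cl(T)$, each $S_t$ is $G$-invariant. Also $S_n=S$. Let $t$ be minimal with $|S_t|\ge n/2$, and set $S'=S_t$. If $t=0$, then $G^{S'}$ is trivial and there is nothing to prove. Assume $t\ge1$.

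Let $T^*$ be the union of $\lfloor\log n\rfloor+1$ independent random $t$-subsets of $S$. The expected number of points of $S'$ outside $\cl(T^*)$ is less than one. So for some choice of $T^*$, the group $G_{(T^*)}$ acts trivially on $S'$. Hence
\begin{equation}\label{eq:base}
\log|G^{S'}|\le\log[G:G_{(T^*)}]\le|T^*|\log N=O(t\log^2N).
\end{equation}

Now let $\mathcal U$ and $\mathcal V$ consist of the subsets of $S$ of sizes $t-1$ and $t$. Let $E$ contain the pairs $(T,T\cup\{i\})$ with $T\in\mathcal U$ and $i\in S\setminus\cl(T)$. For such a pair, some element of $G_{(T)}$ moves $i$. This element preserves $T$ but not $T\cup\{i\}$, so the two inputs have different automorphism groups.

By minimality of $t$, more than $n/2$ points of $S$ each lie outside $\cl(T)$ for more than half of the sets $T\in\mathcal U$. Thus $|E|\ge|\mathcal U|n/4$. Since $|\mathcal V|\le|\mathcal U|n/t$, Lemma~\ref{lem:adv} gives $Q=\Omega(\sqrt{nt})$. Combine this with \eqref{eq:base}.
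\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
For the lower bound it suffices to consider binary strings. Start with $S=[N]$, and repeatedly remove the set $S'$ given by Lemma~\ref{lem:peel}. This partitions $[N]$ into at most $\log N+1$ invariant sets, and shows that $\sigma(G)=O(Q\log^2N)$.

For the upper bound, take a partition attaining $\sigma(G)$. An element of $G$ preserves $x$ exactly when its restriction to each part $S$ preserves $x|_S$. Parts with trivial $G^S$ need no queries. On every other part, compute $\Aut_{G^S}(x|_S)$ by Theorem~\ref{thm:upper}, taking the most frequent answer among $O(\log N)$ runs. Summing the costs proves the bound.
\end{proof}

The same argument shows that computing $\Iso_G(x,y)$ has complexity $(\sigma(G)+\sqrt N)\cdot N^{\pm o(1)}$ for every $G$. For the upper bound, one Grover search compares $x$ and $y$ on the parts where $G$ acts trivially. For the lower bound, consider the cases $y=x$ and $x=0^N$.

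We end this section by showing that closure under composition is essential.

\begin{observation}\label{obs:sets}
For every $\delta>0$ and infinitely many $N$, there is a set $\mathcal F\subseteq S_N$ of size $N^{O_\delta(1)}$ such that deciding whether $x\circ g=y$ for some $g\in\mathcal F$ takes $\Omega(N^{1-\delta})$ quantum queries.
\end{observation}
\begin{proof}
Sherstov \cite{She22} constructed DNF formulas of polynomial size on $n$ variables with approximate degree $\Omega(n^{1-\delta})$. Evaluating them takes $\Omega(n^{1-\delta})$ quantum queries \cite{BBCMW01}. Given an assignment $z$, let $x=y=(z,\bar z,1^n)$. For each term, put into $\mathcal F$ a permutation that swaps the positions of its literals with distinct positions in the last block. This permutation preserves $x$ exactly when $z$ satisfies the term.
\end{proof}

\section{Hypergraphs and Boolean Functions}\label{sec:apps}

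\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
For the upper bound, apply Theorem~\ref{thm:upper} with $N=\binom nq$ and $\log|G|\le n\log n$.

For the lower bound, put $t=\lfloor n/(2q)\rfloor$. Let $\mathcal U$ and $\mathcal V$ be the sets of hypergraphs consisting of $t$ and of $t+1$ pairwise disjoint edges. A fixed member of $\mathcal U$ is isomorphic to all of $\mathcal U$ and to none of $\mathcal V$. The inclusion relation is biregular with degrees $\binom{n-qt}q=\Omega(n^q)$ and $t+1=\Omega(n)$. Lemma~\ref{lem:adv} gives $\Omega(n^{(q+1)/2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boolean}]
Here $N=2^n$, and each of the three groups has $\log|G|\le n^2+n$. Theorem~\ref{thm:upper} gives $2^{n/2+O(\sqrt{n\log n})}$ queries. Deciding equivalence to the zero function is unstructured search, which takes $\Omega(2^{n/2})$ queries.
\end{proof}

\section{Open Problems}\label{sec:open}
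\begin{itemize}
\item Is $\tilde O(\sqrt{N\log|G|})$ achievable for every group? Our overhead comes from recomputing the weights from scratch for each randomly permuted copy of the input.
\item Which parameter of $G$ governs the \emph{decision} problem? It is not always $\sigma(G)+\sqrt N$. The group generated by $N/2$ disjoint transpositions has $\sigma(G)=\Theta(N)$, yet one Grover search decides isomorphism.
\item For which groups can the query bound of Theorem~\ref{thm:upper} be attained in time polynomial in $N$?
\end{itemize}

\end{document}
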